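\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\def\RR{{\mathrm R}}
\def\WW{{\mathrm W}}
\def\EE{{\mathrm E}}
\def\Rc{{\mathrm{Rc}}}
\def\Rm{{\mathrm{Rm}}}
\def\bR{{\mathbb R}}
\def\tr{\operatorname{tr}}
\def\fl{{\mathrm{flat}}}

\begin{document}

\title[Singularities With Bounded Scalar Curvature]{Curvature Pinching And Ricci Flow Singularities With Bounded Scalar Curvature In All Dimensions Above Four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every closed manifold of dimension $n\geq5$ carries a Ricci flow which becomes singular in finite time while its scalar curvature stays bounded. The Weyl tensor blows up at a polynomial rate, and the singularity model is the product of the Eguchi--Hanson space with $\bR^{n-4}$. Together with the recent extension theorem in dimension four, this determines the dimensions in which the scalar curvature detects all singularities. We also extend X. Cao's pinching estimate for the traceless Ricci tensor to concave bounds on the Weyl tensor.
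\end{abstract}

\section{\textbf{Introduction}}

Let $M$ be a closed manifold of dimension $n$, and let $g(t)$, $t\in[0,T)$, be a maximal solution of Hamilton's Ricci flow
\[
\partial_tg=-2\Rc
\]
with $T<\infty$. R. Hamilton \cite{H1} proved that the curvature tensor $\Rm$ is unbounded, and N. Sesum \cite{Se} proved the same for the Ricci tensor $\Rc$. The scalar curvature conjecture asserts that the scalar curvature $\RR$ is unbounded as well. This holds for $n\leq3$ by the work of Hamilton and T. Ivey \cite{H2,I}, for K\"ahler flows by Z. Zhang \cite{Z}, and for Type I solutions by J. Enders, R. M\"uller and P. Topping \cite{EMT} and by N. Le and Sesum \cite{LS}.

Improving an estimate of D. Knopf \cite{K}, X. Cao \cite{C} bounded the traceless Ricci tensor $\EE$ in terms of $\RR$ and the Weyl tensor $\WW$. He deduced an alternative for flows of positive scalar curvature: either $\RR$ is unbounded, or $\WW$ is unbounded and the dilation limit is Ricci-flat. Flows with bounded scalar curvature were studied further by B. Wang \cite{W}, R. Bamler and Q. Zhang \cite{BZ}, Bamler \cite{B}, and R. Buzano and G. Di Matteo \cite{BD}, among others. Two recent preprints of OpenAI treat the two ends of the range of dimensions. The conjecture is proved for $n=4$ in \cite{O4}. In \cite{O} it is disproved on $S^2\times S^{q+1}$ for a sufficiently large $q\geq10$, by estimating the doubly warped flows of M. Stolarski \cite{St}.

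In this paper we settle all the remaining dimensions. Our main result, Theorem \ref{main}, is that \emph{the conjecture fails on every closed manifold of dimension $n\geq5$}. The mechanism differs from that of \cite{O}. We use a family of small Eguchi--Hanson spaces over $\bR^{n-4}$, described by a parameter $\zeta\in\bR^3\setminus\{0\}$. To leading order, the Ricci flow moves $\zeta$ by the linear heat equation. Since $\zeta$ is a vector, it can reach zero at an isolated point of space-time, and can do so to very high order. The curvature then blows up, but the Ricci tensor is so much smaller that $\RR$ stays bounded.

Our analysis follows the scheme of S. Brendle and N. Kapouleas \cite{BK}, who built an ancient four-dimensional flow from Eguchi--Hanson spaces using weighted estimates, Liouville theorems and Schauder's fixed point theorem. Families of Eguchi--Hanson spaces occur in elliptic problems in the work of D. Joyce and S. Karigiannis \cite{JK} and Y. Li \cite{Li}. Our singularity is a parabolic analogue of the Calabi--Yau singularities of H.-J. Hein, A. Naber and G. Sz\'ekelyhidi (see \cite{Sz}). High modes of the linearized equation are used to produce fast blow-up in \cite{St}, and our last step, a barrier for $\RR$ obtained from a weighted Ricci bound, is also the last step in \cite{O}.

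We write $A\lesssim B$ for $A\leq CB$, and $A\asymp B$ if also $B\lesssim A$. Repeated indices are summed. Throughout, $d=n-4$, and $\chi_0$ is a smooth function with values in $[0,1]$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$.

In Section 2 we collect the evolution equations and the facts we need about the Eguchi--Hanson space. Section 3 contains the extension of Cao's estimate. In Section 4 we state the main theorem and build an approximate flow. Section 5 contains the linear theory, and Section 6 completes the proof.

\section{\textbf{Evolution Equations and the Eguchi--Hanson Family}}

Under the Ricci flow we have $(\partial_t-\Delta)\RR=2|\Rc|^2$ and (see \cite{K,C})
\begin{equation}\label{Eeq}
(\partial_t-\Delta)|\EE|^2=-2|\nabla\EE|^2+\tfrac{4(n-2)}{n(n-1)}\RR|\EE|^2-\tfrac{8}{n-2}\tr\EE^3+4\WW(\EE,\EE).
\end{equation}
Given a family of metrics $\bar g(t)$, put $g=\bar g+u$ and $Y^k=g^{ij}(\Gamma^k_{ij}-\bar\Gamma^k_{ij})$. The Ricci--DeTurck flow $\partial_tg=-2\Rc(g)+L_Yg$ is equivalent to
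\begin{equation}\label{DT}
\partial_tu=\Delta_Lu+Q(u)-F,\qquad F=\partial_t\bar g+2\Rc(\bar g).
\end{equation}
Here $\Delta_L$ is the Lichnerowicz Laplacian of $\bar g$, and
\[
Q(u)=u*\nabla^2u+\nabla u*\nabla u+\Rm(\bar g)*u*u,
\]
with coefficients that are smooth in $u$ for $|u|\leq\frac12$ (see \cite{Sh}).

Let $X=T^*S^2$. The complement of its zero section is $(\mathbb H\setminus\{0\})/\pm1$, with quaternionic coordinate $z$. Put $s=|z|$. Let $V_1,V_2,V_3$ be the vector fields $z\mathbf i,z\mathbf j,z\mathbf k$, with dual forms $\sigma_1,\sigma_2,\sigma_3$ on the spheres. With $\hat r=(s^4+1)^{1/4}$, the Eguchi--Hanson metric is $h=e_0^2+e_1^2+e_2^2+e_3^2$, where
\[
e_0=\frac s{\hat r}\,ds,\qquad e_1=\frac{s^2}{\hat r}\sigma_1,\qquad e_2=\hat r\sigma_2,\qquad e_3=\hat r\sigma_3.
\]
It is complete, hyperk\"ahler and not flat, and $V_1$ is a Killing field. Its volume form is $\hat r^3d\hat r\wedge\sigma_1\wedge\sigma_2\wedge\sigma_3$ and $|\nabla\hat r|^2=1-\hat r^{-4}$. Hence
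\begin{equation}\label{lapr}
\Delta\hat r=3\hat r^{-1}+\hat r^{-5}.
\end{equation}
The fields $s\partial_s$ and $U_j=\frac{s^2}{2\hat r^2}V_j$, $j=2,3$, are smooth on $X$: up to constants they are $\nabla\hat r^2$ and its images under two of the complex structures. By \cite[Proposition 2.1]{BK}, where the result is credited to O. Biquard and D. Page, the tensors
\begin{align*}
\kappa_1&=h-\tfrac12L_{s\partial_s}h=\hat r^{-4}(-e_0^2-e_1^2+e_2^2+e_3^2),\\
\kappa_2&=L_{U_2}h=2\hat r^{-4}(e_0e_2+e_1e_3),\\
\kappa_3&=L_{U_3}h=2\hat r^{-4}(e_0e_3-e_1e_2)
\end{align*}
are trace-free, divergence-free and annihilated by $\Delta_L$. They satisfy $\langle\kappa_a,\kappa_b\rangle=4\hat r^{-8}\delta_{ab}$ and $\int_X\langle\kappa_a,\kappa_b\rangle=\pi^2\delta_{ab}$. The next lemma is well known.

\begin{lemma}\label{ker}
On $(X,h)$ we have $\Delta_L\leq0$ on $L^2$. If $\Delta_Lv=0$ and $|v|\lesssim\hat r^{-1}$, then $v$ lies in the span of the $\kappa_a$.
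\end{lemma}

\begin{proof}
Orient $X$ so that $\Lambda^-$ has a parallel frame. The trace-free symmetric tensors form the bundle $\Lambda^+\otimes\Lambda^-$. So $-\Delta_L$ is the Hodge Laplacian on a function and three self-dual forms, which gives the first claim. A decaying harmonic function vanishes. It remains to show that the harmonic self-dual forms $\phi=O(\hat r^{-1})$ are the multiples of $\phi_0=d(\hat r^{-2}\sigma_1)$, whose class generates $H^2(X;\bR)$.

The $1$-form $*d\phi$ is harmonic and decays, so it vanishes by Bochner's formula. Subtracting a multiple of $\phi_0$, we may assume that $\phi$ is exact. The flat Laplacian of $\phi$ is $O(s^{-7})$. Thus $\phi=s^{-2}\phi_1+O(s^{-3})$ with $\phi_1$ constant, and $d\phi=0$ forces $\phi_1=0$. Then $\phi$ has a primitive which is $O(s^{-2})$, and Stokes' theorem gives $\int|\phi|^2=\int\phi\wedge\phi=0$.
\end{proof}

\begin{lemma}\label{liou}
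Let $v$ be a symmetric $2$-tensor on $(\bR^d\times X)\times(-\infty,0]$ with $|\nabla^jv|\lesssim\hat r^{-1-j}$ for $j\leq2$, and suppose that
\[
\partial_tv=\Delta_Lv-\xi^a\kappa_a,\qquad \xi^a(x,t)=\int_{\{x\}\times X}\langle v,\kappa_a\rangle.
\]
Then $v=0$. The same holds on $[-T_0,0]$ if $v(-T_0)=0$.
\end{lemma}

\begin{proof}
The function $\xi$ is bounded and solves $(\partial_t-\Delta_x)\xi=-\pi^2\xi$, so $\xi=0$ in both cases. The second case now follows from uniqueness for bounded solutions.

In the first case, fix $x_*$ and put $v_*(t)=(e^{|t|\Delta_x}v(t))(x_*)$ for $t<0$. Its components are functions, $1$-forms and a symmetric tensor on $X$. They solve $\partial_tv_*=\Delta_Lv_*$ on $X$, and $\Delta_L\leq0$ on each of them. The solution $\partial_tv_*$ is $O(\hat r^{-3})$, hence bounded in $L^2\cap L^\infty$. By the spectral theorem, $\|\partial_t^2v_*(t)\|_{L^2}\lesssim(t-t')^{-1}$ for all $t'<t$. So $v_*$ is affine in $t$, and being bounded it is static. Its scalar and $1$-form components vanish by the maximum principle. Its tensor component is orthogonal to the $\kappa_a$, and vanishes by Lemma \ref{ker}. Letting $t\to0$ gives $v(x_*,\cdot,0)=0$. Earlier times are treated in the same way.
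\end{proof}

We now scale and rotate $h$. Put $\gamma(\vartheta,\varphi)=e^{\vartheta\mathbf k/2}e^{\varphi\mathbf j/2}$ and
\[
\zeta=\mu\,\gamma\,\mathbf i\,\bar\gamma\in\operatorname{Im}\mathbb H=\bR^3,\qquad \lambda=\mu^{1/2}=|\zeta|^{1/2}.
\]
Then $(\mu,\vartheta,\varphi)$ are spherical coordinates for $\zeta$. We require $|\varphi|\leq\pi/4$ and let $\vartheta$ range over a fixed bounded interval. The choice of $\vartheta$ is regarded as part of $\zeta$. Define a diffeomorphism and a metric of $X$ by
\[
\Psi_\zeta(z)=\lambda^{-1}z\,\gamma(\beta\vartheta,\beta\varphi),\quad \beta=1-\chi_0(s/\lambda),\qquad h_\zeta=\mu\,\Psi_\zeta^*h.
\]
Put $r_\zeta=(s^4+\lambda^4)^{1/4}$. For $s\geq\lambda$ we have $|\nabla^i(h_\zeta-h_\fl)|\lesssim\lambda^4s^{-4-i}$. Also
\begin{equation}\label{int}
\int_Xr_\zeta^{-j}\,d\mathrm{vol}_{h_\zeta}\asymp\lambda^{4-j}\qquad(j>4).
\end{equation}

\begin{lemma}\label{fam}
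There are vector fields $Z_1,Z_2,Z_3$ on $X$, smooth in $\zeta$, with the following properties. Put $D_a=\partial/\partial\zeta^a-L_{Z_a}$ and $o_a=D_ah_\zeta$, and take all norms with respect to $h_\zeta$.
\begin{enumerate}
\item The $o_a$ are obtained from the $\Psi_\zeta^*\kappa_a$ by an orthogonal matrix. In particular $\int_X\langle o_a,o_b\rangle=\pi^2\delta_{ab}$.
\item For all $i,j\geq0$,
\[
|\nabla^i\partial_\zeta^{j+1}h_\zeta|+|\nabla^i\partial_\zeta^jo_a|+r_\zeta^{-1}|\nabla^i\partial_\zeta^jZ_a|\lesssim\lambda^{2-2j}r_\zeta^{-4-i}.
\]
\item The tensors $S_{ab}=D_ao_b-\frac12(o_ah_\zeta^{-1}o_b+o_bh_\zeta^{-1}o_a)$ are $L^2$-orthogonal to every $o_c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a variation of $\zeta$, and write $2\bar\gamma\dot\gamma=b_1\mathbf i+b_2\mathbf j+b_3\mathbf k$. Then $\dot\zeta=\gamma(\dot\mu\,\mathbf i+\mu b_3\mathbf j-\mu b_2\mathbf k)\bar\gamma$. On $s\geq1$ the field $\dot\Psi\circ\Psi^{-1}$ equals $-\frac{\dot\mu}{2\mu}s\partial_s+\frac12b_jV_j$. Hence on all of $X$
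\[
\dot\Psi\circ\Psi^{-1}=-\tfrac{\dot\mu}{2\mu}s\partial_s+\tfrac12b_1V_1+b_2U_2+b_3U_3+\tilde Z,
\]
where $\tilde Z$ is smooth, linear in $\dot\zeta$, and $O(\hat r^{-3}|\dot\zeta|/\mu)$. Defining $Z_a$ by $\Psi^*\tilde Z=\dot\zeta^aZ_a$, we obtain
\[
\dot\zeta^ao_a=\Psi^*(\dot\mu\,\kappa_1+\mu b_2\kappa_2+\mu b_3\kappa_3).
\]
This proves (1). By scaling, it suffices to prove (2) for $\lambda=1$. It then follows from compactness on $s\leq2$ and from the explicit formulas on $s\geq2$.

For (3), put $\Gamma_{abc}=\int\langle S_{ab},o_c\rangle$. We have $D_ao_b-D_bo_a=L_{\Omega_{ab}}h_\zeta$, where
\[
\Omega_{ab}=\partial_bZ_a-\partial_aZ_b+[Z_a,Z_b]=O(r_\zeta^{-3}).
\]
Since $o_c$ is divergence-free, $\Gamma_{abc}=\Gamma_{bac}$. Next apply $D_a$ to the form $\langle o_b,o_c\rangle d\mathrm{vol}$ and integrate. The Lie derivative integrates to zero, and $D_a\,d\mathrm{vol}=0$ because $o_a$ is trace-free. Thus
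\[
0=\partial_a(\pi^2\delta_{bc})=\int\langle D_ao_b,o_c\rangle+\langle o_b,D_ao_c\rangle-2\tr(o_ao_bo_c)=\Gamma_{abc}+\Gamma_{acb}.
\]
An array which is symmetric in its first two indices and skew in its last two is zero.
\end{proof}

\section{\textbf{A Pinching Estimate for Concave Weyl Bounds}}

The following estimate is elementary, and is not used in the later sections.

\begin{theorem}\label{pinch}
Let $g(t)$ be a Ricci flow on a closed manifold of dimension $n\geq3$. Choose $c\geq0$ with $S=\RR+c>0$ at $t=0$, and put $C_0=\max\{5,\max_{t=0}|\EE|/S\}$. Let $\Phi$ be smooth, positive, nondecreasing and concave on $(0,\infty)$. If $|\WW|\leq\Phi(S)$ on $M\times[0,t]$, then on this set
\[
|\EE|\leq C_0S+\sqrt{2S\,\Phi(S)}.
\]
In particular, for every $\theta\in[0,1]$,
\begin{equation}\label{theta}
|\EE|\leq C_0S+S^{(1+\theta)/2}\max_{M\times[0,t]}\sqrt{2|\WW|/S^\theta}.
\end{equation}
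\end{theorem}

\begin{remark}
The case $\theta=1$ of \eqref{theta} is \cite[Theorem 3.1]{C}. The case $\theta=0$ is close to the bounds for $|\Rc|$ by $\sqrt{|\RR||\Rm|}$ in \cite{W,BZ} and, for ancient flows, in \cite{MZ}.
\end{remark}

\begin{proof}
Positivity of $S$ is preserved. By \eqref{Eeq} and Kato's inequality,
\[
(\partial_t-\Delta)|\EE|\leq2|\EE|(S+2|\EE|+|\WW|)\qquad\text{where }\EE\neq0.
\]
The function $\psi(S)=C_0S+\sqrt{2S\Phi(S)}$ is concave and $\psi'\geq\psi/(2S)$. Hence $(\partial_t-\Delta)\psi(S)\geq\psi|\EE|^2/S$. Initially $|\EE|<\psi$. At a first point where $|\EE|=\psi$ we would have $\psi^2/S\leq2S+4\psi+2\Phi$. This is impossible, because $\psi^2/S\geq C_0\psi+2\Phi$ and $\psi>5S$. For \eqref{theta}, take $\Phi$ to be a multiple of $S^\theta$.
\end{proof}

\section{\textbf{Finite-time Singularities with Bounded Scalar Curvature}}

We come to the main theorem of the paper.

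\begin{theorem}\label{main}
Let $M$ be any closed manifold of dimension $n\geq5$, and let $N\geq20$ be an integer. There is a smooth maximal Ricci flow $(M,g(t))$, $t\in[0,T)$, with $T<\infty$, such that
\[
\sup_{M\times[0,T)}|\RR|<\infty,\qquad \max_M|\WW|(\cdot,t)\asymp(T-t)^{-N}.
\]
Every dilation limit about points of maximal curvature is, up to scaling, the static Ricci-flat product $\bR^{n-4}\times(X,h)$.
\end{theorem}

\begin{corollary}
\begin{enumerate}
\item The scalar curvature conjecture holds in dimension $n$ if and only if $n\leq4$.
\item For $n\geq5$, the Weyl term in Theorem \ref{pinch} cannot be replaced by any locally bounded function of $\RR$, even one depending on the flow.
\item For every $n\geq7$ there is a closed flow which becomes singular in finite time and has positive, bounded scalar curvature. So the second alternative of \cite[Theorem 4.1]{C} occurs in these dimensions.
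\end{enumerate}
\end{corollary}

\begin{proof}
For $n\leq4$, (1) is contained in \cite{H2,I} and \cite[Theorem 1.1]{O4}, which says that a closed four-dimensional flow with bounded $\RR$ extends past any finite time. For $n\geq5$ it is Theorem \ref{main}. In our examples $\Rc$, and hence $\EE$, is unbounded by \cite{Se}. This gives (2). For (3), multiply an example of dimension $n-2$ by the round $S^2$ which becomes extinct at time $T+\epsilon$. On $[T-\epsilon,T)$ the scalar curvature of this sphere lies between $(2\epsilon)^{-1}$ and $\epsilon^{-1}$. Take $\epsilon$ small.
\end{proof}

\begin{remark}
The proof of Theorem \ref{main} uses no result of \cite{O} or \cite{O4}. We have not optimized the bound $N\geq20$; by \cite{W}, one must have $N\geq2$. We do not obtain examples of positive scalar curvature when $n=5,6$.
\end{remark}

For the proof we move the singular time to $0$, and fix
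\[
m=N-1\geq19,\qquad K=3m-\tfrac{13}2,\qquad\alpha=\tfrac14.
\]
We work on $I=[t_0,t_1]$, where $t_0=-\tau^2$ with $0<\tau\leq1$, and $t_0/2\leq t_1<0$. Implicit constants may depend on $M$, $m$ and the fixed cutoff functions. They never depend on $t_0$, $t_1$ or the function $\eta$ below.

\subsection*{The parameter}
For $x\in\bR^d$ put
\[
\delta=(|x|^2+|t|)^{1/2},\qquad\ell=\delta^3,\qquad\Box=\partial_t-\Delta_x.
\]
Let $P_j=e^{t\Delta}|x|^{2j}$. This is a caloric polynomial, parabolically homogeneous of degree $2j$. For $t<0$ it equals $j!(4t)^jL_j^{(d/2-1)}(|x|^2/4|t|)$. The Laguerre polynomial $L_j^{(d/2-1)}$ has $j$ positive zeros, and consecutive ones have no common zero. So on $\{|x|\leq2,\ -1\leq t<0\}$ the caloric map
\[
\zeta_0=P_m\mathbf i+P_{m+1}\mathbf j
\]
satisfies $\delta^{2m+2}\lesssim|\zeta_0|\lesssim\delta^{2m}$. It has $\varphi=0$ and a continuous angle $\vartheta$. This angle is bounded, since it is bounded on $|x|=2$, and $P_m$ vanishes at only $m$ values of $|x|$ at each time.

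For $j=0,1,2$, the parabolic $C^{j,\alpha}$ norm means the $C^{\alpha,\alpha/2}$ norm of the spatial derivatives of order at most $j$, and also of the time derivative if $j=2$. A norm \emph{at scale} $l$ is computed on a parabolic cylinder of radius $cl$, with times restricted to $I$, after rescaling by $l$. Here $c$ is a small fixed constant. For a function $\eta$ on $\{|x|\leq2\}\times I$ and a weight $\varpi$, let $\|\eta\|_{j;\varpi}$ be the supremum over all points of $\varpi^{-1}$ times the $C^{j,\alpha}$ norm at scale $\delta$. Put
\[
\|\eta\|_*=\|\eta\|_{2;\delta^{2m+5/2}}+\|\nabla\eta\|_{2;\delta^{m+2}}.
\]
We consider $\zeta=\zeta_0+\eta$ with $\|\eta\|_*\leq\epsilon_0$, where $\epsilon_0$ is fixed so that $|\eta|\leq\frac12|\zeta_0|$. The angle of $\zeta$ is chosen within $\pi/2$ of that of $\zeta_0$. Then $\lambda=|\zeta|^{1/2}$ satisfies
\begin{equation}\label{lam}
\delta^{m+1}\lesssim\lambda\lesssim\delta^m,\qquad\lambda/\ell\lesssim\delta^{m-3},
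\end{equation}
and
\begin{equation}\label{dz}
|\nabla\zeta|\lesssim\frac{\lambda^2}\ell,\qquad|\nabla^2\zeta|+|\partial_t\zeta|\lesssim\frac{\lambda^2}{\ell^2},\qquad|\nabla^3\zeta|+|\nabla\partial_t\zeta|\lesssim\frac\lambda{\ell^2}.
\end{equation}
The bounds \eqref{dz} also hold for the $C^{0,\alpha}$ norms at scale $\ell$.

\subsection*{The approximate flow}
Since $\bR^d\times X\cong S^2\times\bR^{n-2}$, we may regard $\bR^d\times X$ as an open subset of a coordinate ball in $M$. Fix a metric $g_M$ on $M$. Fix a cutoff $\omega$ which equals $1$ on $M_1=\{|x|\leq1,\ s\leq3\}$ and has compact support in $M_2=\{|x|<2,\ s<4\}$. Put $\chi=\chi_0(s/\ell)$ and $A_i=\partial_i\zeta^aZ_a$, and define
\begin{align*}
g_\zeta&=|dx|^2+h_\zeta(dz+A_idx^i,\,dz+A_idx^i),\\
\bar g&=\omega\big(\chi g_\zeta+(1-\chi)g_\fl\big)+(1-\omega)g_M.
\end{align*}
Let $O_a=\omega\chi o_a$, where $o_a$ is pulled back by the projection to $X$. We call $\{|x|\leq1,\ s\leq\ell\}$ the \emph{horn}. It lies in $M_1$, and $\bar g$ is flat on the rest of $M_1$. On $M_2$ put
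\[
r=r_{\zeta_0}\asymp r_\zeta,\qquad\rho=\delta+r,\qquad w=\rho^K/r.
\]
Outside $M_2$ put $r=\rho=w=1$. These functions are comparable to $1$ outside $M_1$. In the horn, $r\lesssim\ell$ and $\rho\asymp\delta$. Since $K\geq\frac52(m+1)$, \eqref{lam} gives
\begin{equation}\label{w}
\rho^{m+1}\lesssim r\leq\rho,\qquad w\lesssim r^{3/2}.
\end{equation}

The metric $\bar g_0$ obtained from $\eta=0$ has bounded geometry at scale $r$. For tensors on $M\times I$ we define $\|u\|_{j;\varpi}$ as above, but at scale $r$ and with respect to $\bar g_0$. We write $\|u\|_w=\sup|u|/w$. None of these norms depends on $\eta$. In integrals over $X$, tensors are restricted to the slice $\{x\}\times X$ and the metric is $h_\zeta$.

\begin{lemma}\label{app}
Let $F=\partial_t\bar g+2\Rc(\bar g)$ and $F^\perp=F-(\Box\zeta^a)O_a$.
\begin{enumerate}
\item The metric $\bar g$ is uniformly equivalent to $\bar g_0$, and $\|\bar g\|_{2;1}\lesssim1$. About a point $p$ with $\rho(p)\leq\frac12$, it differs from the static product $|dx|^2+h_{\zeta(p)}$ by $O(\lambda/\ell)$ in $C^{2,\alpha}$ at scale $r$.
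\item $\|F^\perp\|_{0;w/r^2}+\|\Rc(\bar g)\|_{0;w/r^2}\leq C_1$.
\item $|\int_X\langle F^\perp,\chi o_a\rangle|\lesssim\delta^{K-3}$ for $|x|\leq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Outside $M_1$ all scales are comparable to $1$ and the bounds are clear. A cylinder of radius $cr$ which meets the horn has $r\lesssim\ell$. On it, Lemma \ref{fam}(2) and \eqref{dz} show that $h_\zeta-h_{\zeta(p)}$ and $A_i$ have $C^{2,\alpha}$ norm
\[
\lesssim\lambda^4\ell^{-1}r^{-3}+\lambda^3\ell^{-2}r^{-1}\lesssim\lambda/\ell.
\]
Where $s\asymp\ell$, the same estimates give $g_\zeta-g_\fl=O(\lambda^3/\ell^3)$ in $C^{2,\alpha}$. Where $s\gtrsim\ell$, we have $h_{\zeta(p)}-h_\fl=O(\lambda^4/\ell^4)$. This proves (1). It also shows that $F$ and $\Rc(\bar g)$ are $O(\lambda^3\ell^{-5})$ on $\ell/2\leq s\leq\ell$.

On $s\leq\ell/2$ we have $\bar g=g_\zeta$. This is a Riemannian submersion over $\bR^d$ with horizontal frame $\nu_i=\partial_i-A_i$. The fibers are Ricci-flat, and their second fundamental forms are given by
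\[
h_i=(\partial_i-L_{A_i})h_\zeta=\partial_i\zeta^ao_a=O(\lambda^4\ell^{-1}r^{-4}).
\]
These are trace-free and divergence-free. The curvature of the horizontal distribution is
\[
\Omega_{ij}=[\nu_i,\nu_j]=\partial_i\zeta^a\partial_j\zeta^b\Omega_{ab}=O(\lambda^4\ell^{-2}r^{-3}).
\]
By O'Neill's formulas \cite[9.36]{Be}, the horizontal part of $\Rc$ therefore has the form $h_i*h_j+\Omega*\Omega$, and its mixed part has the form $L_\nu\Omega+h_i*\Omega$. The vertical part is
\begin{align*}
2\Rc|_X&=-\sum_i\big((\partial_i-L_{A_i})h_i-h_ih_\zeta^{-1}h_i\big)+\Omega*\Omega\\
&=-(\Delta_x\zeta^a)o_a-\partial_i\zeta^a\partial_i\zeta^bS_{ab}+\Omega*\Omega.
\end{align*}
The vertical part of $\partial_tg_\zeta$ is $\partial_t\zeta^a(o_a+L_{Z_a}h_\zeta)$. Its mixed part is dual to $\partial_tA_i$, and its horizontal part vanishes. By \eqref{dz}, each of these terms, and also $(\Box\zeta^a)O_a$, has $C^{0,\alpha}$ norm
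\begin{equation}\label{Fsize}
\lesssim\lambda^3\ell^{-2}r^{-3}\lesssim\delta^{3m-6}r^{-3}\lesssim w/r^2.
\end{equation}
The same bound holds on $\ell/2\leq s\leq\ell$, and (2) follows.

On $s\leq\ell/2$ we have found that $F^\perp|_X=G+\Omega*\Omega$, where
\[
G=\partial_t\zeta^aL_{Z_a}h_\zeta-\partial_i\zeta^a\partial_i\zeta^bS_{ab}.
\]
On the whole of $X$, the tensor $G$ is $O(\lambda^3\ell^{-2}r^{-3})$ and is orthogonal to the $o_c$, by Lemma \ref{fam}. So the integral in (3) is bounded by a multiple of
\[
\int_{s\geq\ell/2}\lambda^5\ell^{-2}r^{-7}+\int_X\lambda^{10}\ell^{-4}r^{-10}\lesssim\frac{\lambda^5}{\ell^5}+\frac{\lambda^4}{\ell^4}\lesssim\frac{\lambda^3}{\ell^3}\lesssim\delta^{K-3}.\qedhere
\]
\end{proof}

\section{\textbf{The Linear Estimates}}

We damp the directions $o_a$ in the linearized equation. The damping term will be compensated by the motion of $\zeta$. For a symmetric $2$-tensor $u$ on $M\times I$, define
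\[
\xi^a(u)=\int_X\langle u,\chi o_a\rangle\quad(|x|\leq1),\qquad q(u)=\chi_0(|x|)\lambda^{-2}\xi(u),
\]
and
\[
\mathcal Lu=\partial_tu-\Delta_Lu+q^a(u)O_a.
\]
By \eqref{int}, $|\xi|\lesssim\lambda\delta^K\|u\|_w$. Likewise the $C^{0,\alpha}$ norm of $\xi$ at scale $\lambda$ is $\lesssim\lambda\delta^K\|u\|_{0;w}$. Passing to scale $r$ costs a factor $(r/\lambda)^\alpha$. Hence the $C^{0,\alpha}$ norm of $q^aO_a$ at scale $r$ is
\begin{equation}\label{damp}
\lesssim(\lambda/r)^{1-\alpha}\,w\,r^{-2}\|u\|_{0;w}.
\end{equation}

Let $\mathcal P$ be the space of symmetric $2$-tensors on $\bR^d\times\bR^4$ which are invariant under $z\mapsto-z$ and whose coefficients are polynomials of degree at most $K-\frac32$. Note that $K-\frac32$ is an integer. We allow initial values in the finite-dimensional space
\[
\mathcal I=\big\{\omega\,(1-\chi_0(s/2\ell))\,P:\ P\in\mathcal P\big\},\qquad\ell=\ell(x,t_0).
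\]
These tensors vanish in the horn. Put $B_t=\{|x|\leq|t|^{1/2}\leq s\leq2|t|^{1/2}\}$.

Suppose that $u(t_0)\in\mathcal I$ and $\tau$ is small. Then $u(t_0)=P$ on $B_{t_0}$, so the coefficients of degree $j$ in $P$ are $O(\tau^{K-1-j}\|u\|_w)$. Hence the $C^{2,\alpha}$ norm of $u(t_0)$ at scale $r$ is
\begin{equation}\label{init}
\lesssim\frac r\rho\Big(\frac\tau\rho\Big)^{1/2}w\,\|u\|_w.
\end{equation}

\begin{lemma}\label{lin}
If $\tau$ is small, then for every $f\in C^{0,\alpha}$ there is a unique $u\in C^{2,\alpha}$ with
\[
\mathcal Lu=f,\qquad u(t_0)\in\mathcal I,\qquad\int_{B_{t_1}}\langle u(t_1),P\rangle_\fl\,dx\,dz=0\quad\text{for all }P\in\mathcal P.
\]
It satisfies $\|u\|_{2;w}\leq C_2\|f\|_{0;w/r^2}$.
\end{lemma}

\begin{proof}
The Cauchy problem for $\mathcal L$ is uniquely solvable, since the damping term is bounded, of order zero, and local in time. The number of conditions at $t_1$ is $\dim\mathcal I$. By linear algebra it therefore suffices to prove the estimate. Schauder estimates at scale $r$, together with \eqref{damp}, \eqref{init} and interpolation, give
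\begin{equation}\label{sch}
\|u\|_{2;w}\lesssim\|f\|_{0;w/r^2}+\|u\|_w.
\end{equation}
If the estimate fails, there is thus a sequence of such problems with $\tau_j\to0$, $\|u_j\|_w=1$, $\|u_j\|_{2;w}\lesssim1$ and $\|f_j\|_{0;w/r^2}\to0$. Choose space-time points $p_j$ with $|u_j|\geq w/2$. Let $r_j,\rho_j,\lambda_j,w_j$ denote values at $p_j$. We pass to subsequences freely.

The bound for $\partial_tu_j$ and \eqref{init} give $\frac12\lesssim(\tau_j/r_j)^{1/2}+(\tau_j/r_j)^2$. Thus $r_j\lesssim\tau_j$, and $\rho_j\to0$ by \eqref{w}. We rescale space-time by $r_j$ and divide $u_j$ by $w_j$. By \eqref{sch}, we obtain a limit $v$ which is not identically zero. The convergence is locally uniform up to the ends of the time interval. By \eqref{lam} and \eqref{dz}, on bounded rescaled sets we have
\begin{equation}\label{slow}
|\nabla\lambda|+|\partial_t\lambda^2|\lesssim\lambda/\ell\to0.
\end{equation}

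\emph{Case 1: $r_j/\lambda_j$ is bounded.} We rescale by $\lambda_j$ instead, center at the base point and time of $p_j$, and apply $\Psi_{\zeta(p_j)}$. By Lemma \ref{app}(1) and \eqref{dz}, the metrics converge to the static product $\bR^d\times(X,h)$. Also $\rho/\rho_j\to1$, so $|\nabla^iv|\lesssim\hat r^{-1-i}$ for $i\leq2$. The integrals $\xi^a$ converge by dominated convergence, since $\rho\asymp\rho_j$ on the relevant slices of the horn. If the rescaled initial times stay bounded, then $v$ vanishes initially. So $v=0$ by Lemma \ref{liou}, a contradiction.

In the remaining cases $r_j/\lambda_j\to\infty$. By \eqref{slow}, $\lambda/r_j\to0$ on bounded rescaled sets. So away from $\{s=0\}$ the metrics converge to the flat one, and the damping term disappears by \eqref{damp}. We lift $v$ to $\bR^d\times(\bR^4\setminus\{0\})$, where it solves the heat equation and is locally $O(s^{-1})$. It is then a weak solution across $\{s=0\}$, because a cutoff at $s=\epsilon$ produces an error $O(\epsilon^{-1}\epsilon^{-2}\epsilon^4)$. Hence $v$ extends to a smooth caloric tensor on $\bR^n$.

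\emph{Case 2: $r_j/\lambda_j\to\infty$ and $r_j/\rho_j\to0$.} Centering as before, we have $|v|\leq s^{-1}$. If there is a finite initial time, then $v$ vanishes there by \eqref{init}, so $v=0$. Otherwise $v(t)=e^{(t-t')\Delta}v(t')$ gives $|v(t)|\lesssim(t-t')^{-1/2}$ for all $t'<t$, and again $v=0$.

\emph{Case 3: $r_j\asymp\rho_j$.} We center at $x=0$, $t=0$ and keep the whole interval $I$. Its rescalings converge to an interval with ends $-T_0<-T_1\leq0$, where $0<T_0\leq\infty$. We have
\begin{equation}\label{growth}
|v|\lesssim(\delta+s)^K/s.
\end{equation}
If $T_0=\infty$, the average of $|v|$ on a cylinder of large radius $L$ is $O(L^{K-1})$. By the interior derivative estimates, $v$ is a caloric polynomial of parabolic degree at most $K-\frac32$. If $T_0<\infty$, then $v(-T_0)\in\mathcal P$, and the same conclusion follows from uniqueness for solutions of polynomial growth.

If $T_1=0$, then \eqref{growth} gives $v=O((\delta+s)^{K-1})$ near the origin on $\{s\geq\delta\}$. This forces $v=0$. If $T_1>0$, the conditions at $t_1$ pass to the limit. Since $v(-T_1)\in\mathcal P$, they give $v(-T_1)=0$. A caloric polynomial which vanishes at one time is zero. This is the final contradiction.
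\end{proof}

\begin{lemma}\label{heat}
There is a linear operator $\mathcal S$, acting on functions $q(x,t)$ supported in $|x|\leq1$, such that $\Box\mathcal Sq=q$ and
\[
\|\mathcal Sq\|_*\lesssim\|q\|_{0;\delta^{2m+1/2}}+\|\nabla q\|_{0;\delta^m}.
\]
It is also continuous in the uniform norm.
\end{lemma}

\begin{proof}
Write $p=(x,t)$, and let $H$ be the heat kernel, extended by zero to negative times. Let $H_1(p,p')$ be the Taylor polynomial of $p\mapsto H(p-p')$ at $p=0$, of parabolic degree $2m+2$. It is caloric in $p$. Define
\[
\mathcal Sq(p)=\int_{\bR^d\times I}\big(H(p-p')-H_1(p,p')\big)q(p')\,dp'.
\]
Suppose that $|q|\leq\delta^{2m+1/2}$, and write $\delta,\delta'$ for the values at $p,p'$. In parabolic polar coordinates, $dp'$ is a multiple of $\delta'^{\,d+1}d\delta'$.

For $\delta'\geq2\delta$, the kernel is $O(\delta^{2m+3}\delta'^{\,-d-2m-3})$ by homogeneity. For $\delta'\leq2\delta$, the terms of $H_1$ are $O(\delta^j\delta'^{\,-d-j})$ with $j\leq2m+2$, and $H$ has integral $O(\delta^2)$. Each part contributes $O(\delta^{2m+5/2})$, so $|\mathcal Sq|\lesssim\delta^{2m+5/2}$.

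At time $t_0$, the function $\mathcal Sq$ is a polynomial of degree at most $2m+2$ obeying this bound. Its $j$-th derivatives are therefore $O(\delta^{2m+5/2-j})$. The lemma now follows from Schauder estimates at scale $\delta$, applied to $\mathcal Sq$ and then to $\nabla\mathcal Sq$.
\end{proof}

\section{\textbf{The Exact Flow and Its Dilation Limits}}

Put $\Lambda=C_2(C_1+1)$. Let $\mathcal K$ be the set of pairs $(\eta,u)$ with
\[
\|\eta\|_*\leq\epsilon_0,\qquad\|u\|_{2;w}\leq\Lambda,\qquad u(t_0)\in\mathcal I.
\]
It is convex, and it is compact in the uniform topology because $t_1<0$. We claim that
\begin{equation}\label{small}
\|u\|_{1;1}\to0\quad\text{as }\tau\to0,\text{ uniformly on }\mathcal K\text{ and in }t_1.
\end{equation}
Indeed, where $\rho\leq\epsilon$ the norm is $O(\epsilon^{3/2})$ by \eqref{w}. Where $\rho\geq\epsilon$, we have $|u|\leq C_\epsilon(\tau^{1/2}+\tau^2)$ by \eqref{init} and the bound for $\partial_tu$, and we interpolate with the $C^{2,\alpha}$ bound.

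So for small $\tau$ the tensor $\bar g+u$ is a metric, and
\[
\|Q(u)\|_{0;w/r^2}\leq C\Lambda\|u\|_{1;1}\leq1.
\]
Given $(\eta,u)\in\mathcal K$, form $\bar g$, $F^\perp$, $Q$ and $\mathcal L$ from $\zeta=\zeta_0+\eta$. Using Lemmas \ref{lin} and \ref{heat}, define $(\tilde\eta,\tilde u)$ by
\begin{equation}\label{map}
\mathcal L\tilde u=Q(u)-F^\perp,\qquad\tilde\eta=\mathcal Sq(\tilde u).
\end{equation}
Then $\|\tilde u\|_{2;w}\leq\Lambda$, and \eqref{small} applies to $\tilde u$ too. The essential point is that $q(\tilde u)$ is much smaller than this bound suggests.

\begin{lemma}\label{key}
We have $\|\tilde\eta\|_*\to0$ as $\tau\to0$, uniformly on $\mathcal K$ and in $t_1$.
\end{lemma}

\begin{proof}
Write $\xi=\xi(\tilde u)$ and $q=q(\tilde u)$. We first show that, for small $\delta$,
\begin{equation}\label{xieq}
\Box\xi+\pi^2\lambda^{-2}\xi=O(\delta^K/\ell)=O(\delta^{K-3}).
\end{equation}
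Let $v$ be the restriction of $\tilde u$ to the slices. In the horn, $|\nabla^jv|\lesssim\delta^Kr^{-1-j}$ for $j\leq2$. By Lemma \ref{app}(1), applied at each point,
\[
\Box v=\Delta_{L,h_\zeta}v-\lambda^{-2}\xi^b\chi o_b+(Q(u)-F^\perp)|_X+O(\lambda\ell^{-1}\delta^Kr^{-3}).
\]
We have $\xi^a=\int_Xv\cdot\phi_a$, where $\phi_a$ is $\chi o_a$ with raised indices, multiplied by the volume form of $h_\zeta$. By Lemma \ref{fam}(2) and \eqref{dz},
\[
|\phi_a|+\ell|\nabla_x\phi_a|+\ell^2|\Box\phi_a|+\ell^2|\nabla_x^2\phi_a|\lesssim\lambda^2r^{-4}.
\]
We differentiate under the integral and estimate each term by \eqref{int}.
\begin{itemize}
\item The terms in which $\phi_a$ is differentiated contribute $O(\delta^K\ell^{-1}+\delta^K\lambda\ell^{-2})$.
\item Since $\Delta_Lo_a=0$, integration by parts shows that $\Delta_{L,h_\zeta}v$ contributes only on $\ell/2\leq s\leq\ell$. This gives $O(\delta^K\lambda^2\ell^{-3})$.
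\item We have $\int\chi^2\langle o_a,o_b\rangle=\pi^2\delta_{ab}+O(\lambda^4\ell^{-4})$ and $|\xi|\lesssim\lambda\delta^K$. So the damping term gives $-\pi^2\lambda^{-2}\xi^a+O(\delta^K\lambda^3\ell^{-4})$.
\item Since $|Q(u)|\lesssim\delta^{2K}r^{-4}$, this term gives $O(\delta^{2K}\lambda^{-2})$. That is $O(\delta^{K-3})$, because $K\geq2m-1$.
\item The term $F^\perp$ gives $O(\delta^{K-3})$, by Lemma \ref{app}(3).
\item The last error term gives $O(\delta^K\ell^{-1})$.
\end{itemize}
As $\lambda\lesssim\ell$, this proves \eqref{xieq}.

Put $k=K-3+2m$. Since $\lambda^{-2}\gtrsim\delta^{-2m}$ and $|\Box\delta^k|\lesssim\delta^{k-2}$, there is a fixed $\delta_0>0$ such that \eqref{xieq} and
\[
(\Box+\pi^2\lambda^{-2})\delta^k\gtrsim\delta^{K-3}
\]
hold for $\delta\leq2\delta_0$. Take $\tau\leq\delta_0$. The function $\xi$ vanishes at $t_0$ and is bounded on $|x|=\delta_0$. By the maximum principle, $|\xi|\lesssim\delta^k$ on $|x|\leq\delta_0$.

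Now \eqref{xieq} gives $\lambda^2|\Box\xi|\lesssim\delta^k$. For $\delta\leq\delta_0/2$, the local estimate for the heat equation with bounded right side and zero initial values bounds the $C^{1,\alpha}$ norm of $\xi$ at scale $\lambda$ by $C\delta^k$. By \eqref{lam}, the corresponding norm of $q$ is $O(\delta^{K-5})$. Passing to scale $\delta$, and using $\delta/\lambda\lesssim\delta^{-m}$, we find that the $C^{0,\alpha}$ norms of $q$ and $\nabla q$ are respectively
\[
\lesssim\delta^{K-5-m\alpha}\lesssim\delta\cdot\delta^{2m+1/2},\qquad\lesssim\delta^{K-6-m-m\alpha}\lesssim\delta\cdot\delta^m.
\]
Here we used $m\geq19$ and $\alpha=\frac14$. So the region $\delta\leq\epsilon$ contributes $O(\epsilon)$ to the right side in Lemma \ref{heat}. On the region $\delta\geq\epsilon$, we have $q\to0$ in $C^{1,\alpha}$ as $\tau\to0$, by \eqref{small}. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
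\emph{Existence.} Fix $\tau$ so small that \eqref{map} maps $\mathcal K$ into itself for every $t_1$. This map is continuous. Indeed, on $\mathcal K$ uniform convergence implies convergence of $\eta$, $\nabla\eta$ and $u$ in $C^{2,\alpha'}$ for $\alpha'<\alpha$. So any limit of the corresponding $\tilde u$ solves the limiting problem, whose solution is unique by Lemma \ref{lin}. Schauder's theorem now gives a fixed point.

At a fixed point $\Box\zeta=\Box\eta=q(u)$. Therefore
\[
\partial_tu-\Delta_Lu=Q(u)-F^\perp-(\Box\zeta^a)O_a=Q(u)-F,
\]
which is \eqref{DT}. The bounds do not depend on $t_1$. Letting $t_1\to0$ along a subsequence, we obtain $(\eta,u)$ on $[t_0,0)$ with the same bounds, solving \eqref{DT} and $\Box\zeta=q(u)$.

This solution is smooth for $t>t_0$. Suppose that locally $u\in C^{j,\alpha}$ and $\zeta\in C^{j+1,\alpha}$, with $j\geq2$. Then $q\in C^{j,\alpha}$, so $\zeta\in C^{j+2,\alpha}$ and $\bar g\in C^{j+1,\alpha}$. The Ricci--DeTurck equation then gives $u\in C^{j+1,\alpha}$.

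Pulling $g=\bar g+u$ back by the flow of $-Y$ gives a smooth Ricci flow on $[t_0/2,0)$. The assertions of the theorem are invariant under diffeomorphisms, so we verify them for $g$.

\emph{The scalar curvature.} By Lemma \ref{app} and \eqref{w},
\begin{equation}\label{ric}
|\Rm(g)|\lesssim r^{-2},\qquad|\Rc(g)|\lesssim w\,r^{-2}\lesssim r^{-1/2}.
\end{equation}
Put $\mathcal H=\partial_t-\Delta_g-Y\cdot\nabla$. Then $0\leq\mathcal H\RR=2|\Rc|^2\lesssim r^{-1}$. In particular $\RR$ is bounded below.

For the upper bound, consider the bounded function $b=\omega r_\zeta$. By \eqref{lapr} and scaling, $\Delta_{h_\zeta}r_\zeta\geq3/r_\zeta$. By \eqref{dz},
\[
|\nabla_xr_\zeta|+r|\nabla_z\nabla_xr_\zeta|+r|\nabla_x^2r_\zeta|+r|\partial_tr_\zeta|\lesssim\lambda/\ell,
\]
while $|\nabla_zr_\zeta|+r|\nabla^2_zr_\zeta|\lesssim1$. As $\rho\to0$, the quantities $\lambda/\ell$ and $r|Y|$ tend to zero. So does the $C^1$ distance at scale $r$ between $g$ and the product in Lemma \ref{app}(1). Hence $\mathcal Hb\leq-2/r_\zeta$ where $\rho$ is less than a fixed constant. Elsewhere $\mathcal Hb$ and $\mathcal H\RR$ are bounded. Thus
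\[
\mathcal H(\RR+C_3b)\leq C_4\qquad\text{on }M\times[t_0/2,0)
\]
for suitable constants. By the maximum principle, $\RR$ is bounded above.

\emph{The Weyl tensor.} Since $r^2\gtrsim|t|^{m+1}=|t|^N$, \eqref{ric} gives $|\Rm|\lesssim|t|^{-N}$ and $|\Rc|\lesssim|t|^{-N/4}$. Let $x_t$ be a zero of $P_m(\cdot,t)$. Then $|x_t|\asymp|t|^{1/2}$ and
\[
\lambda(x_t,t)^2\asymp|P_{m+1}(x_t,t)|\asymp|t|^N.
\]
By Lemma \ref{app}(1) and \eqref{w}, the maximum of $|\Rm(g)|$ on the slice over $x_t$ is $\gtrsim\lambda^{-2}$ when $|t|$ is small. Hence $\max|\Rm|\asymp\max|\WW|\asymp|t|^{-N}$ for $t$ near $0$, and the flow does not extend past $0$. We restrict it to such times and translate the time variable.

\emph{The dilation limits.} At a point of maximal curvature, \eqref{ric} gives $r^2\lesssim|t|^N\lesssim\lambda^2$. So we are in Case 1 of the proof of Lemma \ref{lin}, and the dilations of $\bar g$ converge to the static product $\bR^d\times(X,h)$, up to scale. Since $w\to0$, the dilated $u$ tends to zero in $C^2$, and the dilated $Y$ tends to zero in $C^1$. The dilations of the Ricci flow therefore have the same limit, and the convergence is smooth by Shi's derivative estimates \cite{Sh}.
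\end{proof}

\end{document}
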